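\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}^{\dagger}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EF}{\mathcal{EF}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gap}{\operatorname{gap}}
\numberwithin{equation}{section}

\title{Ending foliations, the fine curve graph, and infinite type surfaces}
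\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Klarreich, the Gromov boundary of the curve graph of a finite type surface is the space of ending laminations. For the hyperbolic graphs used to study big mapping class groups and homeomorphism groups, laminations and foliations were known to account only for part of the boundary. We show that the whole boundary of the \emph{fine curve graph} of a closed orientable surface of positive genus is homeomorphic to the space of \emph{ending foliations}. These are minimal foliations without closed leaves whose plaques are allowed to be arbitrary continua. It follows that a homeomorphism acts loxodromically exactly when its stable and unstable continua form two distinct ending foliations. We deduce a description of the boundary of the nonseparating curve graph of every surface of finite positive genus. We also identify the boundary of the \emph{loop graph} of an infinite type surface with a space of geodesic laminations in the coarse Hausdorff topology.
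\end{abstract}

\maketitle

\section{Introduction}

Mapping class groups of infinite type surfaces and homeomorphism groups of closed surfaces are both out of reach of the classical curve graph, but both act on hyperbolic graphs modeled on it. If an infinite type surface $S$ has an isolated puncture $p$, then the group $\MCG(S;p)$ of mapping classes fixing $p$ acts on the \emph{loop graph} $L(S;p)$. This graph goes back to Calegari \cite{Cal} and is hyperbolic by work of Bavard \cite{Bav} (see also \cite{AFP,BW2}). If $S$ has finite positive genus, then $\MCG(S)$ acts on the \emph{nonseparating curve graph} $\NC(S)$, which is hyperbolic by Aramayona--Valdez \cite{AV} and Rasmussen \cite{Ras}. For a closed surface $\Sigma$ of positive genus, $\Homeo(\Sigma)$ acts on the \emph{fine curve graph} $\C(\Sigma)$, which was introduced and shown to be hyperbolic by Bowden--Hensel--Webb \cite{BHW1}. All surfaces in this paper are orientable.

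Much of the usefulness of the curve graph comes from Klarreich's theorem \cite{Kla}, which identifies its Gromov boundary with the space of ending laminations. No such theorem has been available for the three graphs above. Bavard--Walker \cite{BW1,BW2} described $\partial L(S;p)$ by cliques of rays, singled out by their position in an auxiliary graph. Chen--Rasmussen \cite{CR} took up the problem of finding a description by laminations. They discovered \emph{$2$-filling rays}, whose limit sets can fill the surface and have all leaves but one dense, and which nevertheless give no boundary point. Abbott--Bar-Natan--Vadnere \cite{ABV} described a dense subset of the boundary of the related grand arc graph by laminations. Bowden--Hensel--Webb \cite{BHW2} described a dense subset of $\partial\C(\Sigma)$, coming from singular flat structures and from geodesic laminations of $\Sigma$ minus a finite set, and left the description of the remaining points open.

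Our main goal is to describe \emph{every} boundary point of these three graphs, together with the topology of the boundary. The central case is the fine curve graph, since it contains a quasi-isometric copy of $\NC(S)$ for each surface $S$ of the same genus. Its vertices, which we call \emph{curves}, are the non-contractible simple closed curves in $\Sigma$, regarded as subsets and not up to isotopy. Two curves are adjacent if they are disjoint or, on the torus, if they meet in at most one point.

Let $q\colon\tS\to\Sigma$ be the universal cover and $\Gamma$ its deck group. A \emph{continuum} is a nonempty compact connected set. We write $\K$ for the space of continua in $\tS$ with the Hausdorff topology.

\begin{defn}\label{def:foliation}
A \emph{generalized foliation} of $\Sigma$ is a closed $\Gamma$-invariant set $\F\subset\K$, whose elements are called \emph{plaques}, such that every point is a plaque, every subcontinuum of a plaque is a plaque, and the union of two intersecting plaques is a plaque. The \emph{leaf} through $x\in\tS$ is the union of the plaques containing $x$. A continuum which is not a plaque is a \emph{transversal}. We call $\F$ an \emph{ending foliation} if
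\begin{itemize}
\item[(E1)] no nontrivial element of $\Gamma$ preserves a leaf, and
\item[(E2)] the image in $\Sigma$ of every leaf meets the image of every transversal.
\end{itemize}
\end{defn}

For example, the segments of a fixed irrational slope form an ending foliation of the torus. An ending lamination on a closed hyperbolic surface gives an ending foliation, whose plaques are the continua collapsed to points by the map to the dual $\R$-tree. Pulling back an ending foliation by a map which collapses a small pseudo-arc gives an example whose plaques are not all locally connected.

We give the set $\EF(\Sigma)$ of ending foliations the \emph{coarse Hausdorff topology}. In this topology $\F_n\to\F$ if and only if every subsequential limit of plaques $K_n\in\F_n$ is a plaque of $\F$.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed surface of genus at least one. There is a $\Homeo(\Sigma)$-equivariant homeomorphism
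\[
\partial\C(\Sigma)\longrightarrow\EF(\Sigma),\qquad \xi\longmapsto\F_\xi .
\]
A sequence of curves $c_n$ converges to $\xi$ if and only if every subsequential limit in $\K$ of arcs $K_n\subset q^{-1}(c_n)$ is a plaque of $\F_\xi$.
\end{thm}

Definition \ref{def:foliation} involves no transverse measure and no local product structure. Moreover (E2) concerns whole leaves and carries no uniformity. The lamination in \cite[Theorem 8.1]{CR} has dense leaves with non-dense halves, and this is what produces a $2$-filling ray. A key step in our proof, Proposition \ref{prop:cross}, shows that nothing of this kind can happen for an ending foliation.

In particular, the stabilizer of $\xi$ is the group of homeomorphisms preserving $\F_\xi$. For a loxodromic homeomorphism the invariant foliations can be read off from the dynamics. Given $f\in\Homeo(\Sigma)$ with a lift $\tilde f$, set
\[
\F^s(f)=\Bigl\{K\in\K:\ \sup_{n\ge0}\diam\tilde f^{\,n}(K)<\infty\Bigr\},\qquad \F^u(f)=\F^s(f^{-1}).
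\]

\begin{thm}\label{thm:lox}
A homeomorphism $f$ acts loxodromically on $\C(\Sigma)$ if and only if $\F^s(f)$ and $\F^u(f)$ are distinct ending foliations. In that case they correspond to the repelling and attracting fixed points of $f$, and $\diam\tilde f^{\,n}(K)$ grows at least linearly in $n$ for each continuum $K\notin\F^s(f)$.
\end{thm}

Loxodromic homeomorphisms were previously characterized by rotation sets and by isotopy classes relative to periodic orbits \cite{BHMMW,GM}. Stable and unstable continua of this kind were studied by Garc\'ia-Sassi and Tal \cite{GT1,GT2} in their construction of continuum-wise expansive factors.

We now return to infinite type surfaces. A surface $S$ of finite positive genus has the form $\Sigma\setminus E$, with $E$ closed and totally disconnected \cite{Ric}. Suppose that $S$ is not the closed torus and fix a complete hyperbolic metric of the first kind on $S$. We say that $\F\in\EF(\Sigma)$ is \emph{geodesic on $S$} if there is a geodesic lamination $\Lambda$ on $S$ with the following property: every compact geodesic path in $S$ which lies in a leaf of $\Lambda$, or whose interior misses $\Lambda$, lifts to a path in $\tS$ whose image is a plaque. The foliation also records how the leaves of $\Lambda$ continue through the ends of $S$.

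\begin{thm}\label{thm:nonsep}
The boundary $\partial\NC(S)$ is homeomorphic to the subspace of $\EF(\Sigma)$ consisting of the ending foliations which are geodesic on $S$.
\end{thm}

For the loop graph, geodesic laminations suffice, and there is no restriction on the genus. Let $S$ be an infinite type surface with an isolated puncture $p$ and a complete hyperbolic metric of the first kind. We call a geodesic lamination $\Lambda$ an \emph{ending lamination of $(S,p)$} if
\begin{itemize}
\item[(L1)] some component $P$ of $S\setminus\Lambda$ is a once-punctured disk containing a neighborhood of $p$, and
\item[(L2)] every geodesic ray from $p$ which stays in $P$ has limit set equal to $\Lambda$.
\end{itemize}

\begin{thm}\label{thm:loop}
The boundary $\partial L(S;p)$ is $\MCG(S;p)$-equivariantly homeomorphic to the space of ending laminations of $(S,p)$ with the coarse Hausdorff topology.
\end{thm}

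This is the description asked for in \cite{CR}. Its proof is a fairly short deduction from the theorem of Bavard--Walker and is independent of the rest of the paper. The example in \cite[Theorem 8.1]{CR} shows that (L2) cannot be tested on a single ray.

Several ingredients have precedents. Definition \ref{def:foliation} is close to Artigue's continuum-wise foliations \cite{Art}. The idea of producing a boundary point from the nested sets of curves avoiding longer and longer leaf segments is from \cite{BHW2}, and Proposition \ref{prop:cross} plays the role of the Target Lemma of that paper, which is proved there using flat geometry. Our projections are a version of subsurface projection \cite{MM,LT}. The induction in Lemma \ref{lem:diverge} is Kobayashi's argument \cite{Kob}. The use of Baire category in Proposition \ref{prop:cross} was suggested by classical results on the composants of plane continua \cite{Kra}.

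\subsection{Organization of the paper}
Sections \ref{sec:continua} and \ref{sec:hyp} contain background. In Section \ref{sec:avoid} we study the set of curves avoiding a continuum. We attach an ending foliation to each boundary point in Section \ref{sec:fol}. Section \ref{sec:long} upgrades (E2) to a uniform and stable statement, which we use in Section \ref{sec:points} to finish the proof of Theorem \ref{thm:main}. Theorems \ref{thm:lox}, \ref{thm:nonsep} and \ref{thm:loop} are proved in Sections \ref{sec:lox}, \ref{sec:genus} and \ref{sec:loop}. Section \ref{sec:open} lists some open questions.

\section{Background on continua and curves}\label{sec:continua}

Fix a metric of constant curvature on $\Sigma$ and a base curve $o$. We write $\C=\C(\Sigma)$, and $d$ for its metric. We use the following elementary facts. Every curve has an annular neighborhood, and hence has disjoint parallel copies. So each curve is within distance one of a curve missing a given point, and of a curve passing through that point. Two curves meeting in at most two points are a uniformly bounded distance apart, because there are finitely many such pairs up to homeomorphism. A \emph{fundamental arc} of a curve is an arc in $\tS$ obtained by lifting one circuit of the curve.

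Closed bounded subsets of $\K$ are compact in the Hausdorff metric. Thus a sequence of continua of bounded diameter has, after translating its terms by $\Gamma$, a convergent subsequence. If $x\in K\in\K$, then there is a continuous increasing path in $\K$ from $\{x\}$ to $K$, called an \emph{order arc} \cite[Theorem 14.6]{IN}. In particular $x$ lies in a subcontinuum of $K$ of any given diameter $r\le\diam K$.

A subset of $\tS$ is \emph{free} if it is disjoint from its images under all nontrivial elements of $\Gamma$. For $K\in\K$ we set
\[
\gap(K)=\min_{g\in\Gamma\setminus\{1\}}\operatorname{dist}(K,gK),\qquad Q(K)=\{c\in\C: c\cap q(K)=\emptyset\}.
\]
The function $\gap$ is $2$-Lipschitz on $\K$, and it is positive exactly on the free continua.

\begin{lemma}\label{lem:disk}
A free continuum $K$ lies in the interior of a free closed disk $D$ whose boundary is smooth and lies in any given neighborhood of $K$. Given finitely many curves in $Q(K)$, we can choose $D$ so that they lie in $Q(D)$.
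\end{lemma}

\begin{proof}
Take a compact connected smooth subsurface which contains $K$ in its interior and is so close to $K$ that it is free. Let $D$ be the disk bounded by its outer boundary. If $g\ne1$ and $gD$ met $D$, then these disks would be nested, as their boundaries are disjoint. By Brouwer's theorem $g$ would have a fixed point. So $D$ is free. For the last statement, note that the lifts of a curve are connected and unbounded, so they miss $D$ once they miss $\partial D$.
\end{proof}

The second part of the next lemma is a variant of the crossing number estimate of \cite{BHMMW}.

\begin{lemma}\label{lem:level}
\leavevmode
\begin{enumerate}
\item Let $Y\subset\Sigma$ be compact. Suppose that some map $f\colon\Sigma\to\R/\Z$ is not null-homotopic and that $f|_Y$ lifts to $\R$. Then some curve misses $Y$. In particular, $Q(K)\cap Q(K')\ne\emptyset$ if $K$ and $K'$ are free continua with $q(K)\cap q(K')=\emptyset$.
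\item There is a constant $A_0$ such that every free continuum $K$ satisfies $Q(K)\neq\emptyset$ and $d(o,Q(K))\le A_0(1+\diam K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f$ is not null-homotopic and $J\subset\R/\Z$ is an open arc, then $f^{-1}(J)$ contains a curve. Indeed, a regular level set of a smooth approximation to $f$ is nonzero in homology, so it has a non-contractible component.

For (1), let $e\colon Y\to\R$ be a lift of $f|_Y$ and extend it continuously to $\Sigma$, keeping the same supremum norm. The map $f-e$ is homotopic to $f$ and vanishes on $Y$. Any curve in $(f-e)^{-1}\bigl((\frac14,\frac34)\bigr)$ misses $Y$. The last assertion of (1) holds because $f\circ q$ lifts to $\R$ and $q$ is injective on free sets.

For (2), fix a smooth $f$ which is not null-homotopic and let $Y=q(K)$. The lift of $f\circ q$ is Lipschitz, so we can arrange that $|e|\le m$ for a positive integer $m$ which is bounded linearly in $\diam K$. For $0\le j\le8m$, choose a curve $c_j$ on which $f-\frac{j}{8m}e$ is within $\frac18$ of $\frac{j+1}2\in\R/\Z$. Consecutive curves are disjoint, since $\frac38<\frac12$. We can take $c_0$ independent of $K$, and $c_{8m}\in Q(K)$.
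\end{proof}

A generalized foliation satisfies (E1) if and only if all of its plaques are free.

\begin{lemma}\label{lem:basic}
Let $\F$ be a generalized foliation satisfying \textup{(E1)}.
\begin{enumerate}
\item For each $r$, the plaques of diameter at most $r$ have gap bounded away from zero.
\item Suppose that a bounded set is the union of a plaque $K$ and a family of plaques meeting $K$. Then its closure is a plaque.
\item If continua $T_n$ converge to a transversal $T$, then along a subsequence there are subcontinua $T_n'\subset T_n$ converging to a free transversal. In particular every transversal contains a free transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
The plaques in (1) form a compact set modulo $\Gamma$. The closure in (2) is a Hausdorff limit of finite subunions containing $K$, and these are plaques.

For (3), choose $\epsilon\in(0,1)$ smaller than the distance in $\K$ from $T$ to $\F$, and such that plaques of diameter at most $\diam T+2$ have gap at least $3\epsilon$. For large $n$, an order arc from a point to $T_n$ contains a continuum $T'_n$ at distance exactly $\epsilon$ from $\F$. A subsequential limit $T'\subset T$ is also at distance $\epsilon$ from $\F$. So $T'$ is a transversal, and $\gap(T')\ge3\epsilon-2\epsilon>0$.
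\end{proof}

Formally, the coarse Hausdorff topology on $\EF(\Sigma)$ is generated by the sets $\{\F:\F\cap\mathcal A=\emptyset\}$ with $\mathcal A\subset\K$ compact. Since $\K$ is locally compact and second countable, this topology is second countable, and its convergent sequences are those described in the introduction.

\section{Background on hyperbolic graphs}\label{sec:hyp}

The only substantial fact about $\C$ that we use is that it is connected and Gromov hyperbolic \cite{BHW1}; see \cite{BHMMW} for the version with topological curves. We write $(x|y)$ for the Gromov product based at $o$, extended to $\C\cup\partial\C$. For a set of vertices $Q$ we write $N_rQ$ for its closed $r$-neighborhood and $\partial Q$ for its set of limit points in $\partial\C$, and we put $Q^+=N_1Q\cup\partial Q$.

For each $\xi\in\partial\C$ we fix a quasi-geodesic ray $(\rho_k)_{k\ge0}$ from $o$ to $\xi$, with constants independent of $\xi$. The following are standard consequences of the thinness of triangles; see \cite{BH,Vai}. For each $\kappa$ there is $C\ge1$ such that they hold for all $\kappa$-quasiconvex sets $Q$ and $Q_n$.
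\begin{itemize}
\item[(H1)] If $x,y\in Q^+$, then $(x|y)\ge d(o,Q)-C$.
\item[(H2)] A geodesic from $o$ to a point of $Q$ passes within $C$ of each point of $Q$ nearest to $o$.
\item[(H3)] Suppose that $d(o,Q_n)$ is bounded and that points $x_n\in Q_n^+$ converge to $\xi$. Then there is $k_0$ such that, for each $k\ge k_0$, we have $d(\rho_k,Q_n)\le C$ for all sufficiently large $n$.
\end{itemize}
In particular, if $\xi\in\partial Q$ then $\rho_k\in N_CQ$ for all large $k$. Conversely, if $d(\rho_k,Q)$ is bounded then $\xi\in\partial Q$.

\section{Curves avoiding a continuum}\label{sec:avoid}

In this section we construct a coarse retraction onto $Q(K)$, for a free continuum $K$. We use it to see how $Q(K)$ behaves under unions and limits.

A \emph{bridge} for $K$ is a path $\beta\colon[0,1]\to\Sigma$ which is injective on $(0,1)$, satisfies $\beta^{-1}(q(K))=\{0,1\}$, and lifts to a path joining two different translates of $K$. We ignore its parametrization. We also count each curve in $Q(K)$ as a \emph{closed} bridge, which is its own interior. For a bridge $\beta$, let $Q(K,\beta)$ be the set of curves missing $q(K)\cup\beta$.

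The translates of $K$ form a locally finite family of disjoint compact sets. So a path which is injective on $(0,1)$, and which has a lift meeting two translates of $K$, contains a bridge. It follows that every curve contains a bridge. Distinct bridges in the same curve have disjoint interiors.

\begin{lemma}\label{lem:bridge}
The set $Q(K,\beta)$ is nonempty. There is a constant $A$, depending only on $\Sigma$, such that
\[
\diam\bigl(Q(K,\beta)\cup Q(K,\beta')\bigr)\le A
\]
whenever $\beta=\beta'$ or the interiors of $\beta$ and $\beta'$ share at most one point.
\end{lemma}

\begin{proof}
If $\beta$ is closed, then $Q(K,\beta)$ contains a parallel copy of $\beta$. Otherwise $\beta$ has a lift $\tilde\beta$ from $K$ to some $gK$. Since $H^1(\Sigma;\Z)$ has rank at least two, there is a nonzero homomorphism $\Gamma\to\Z$ vanishing on $g$. Represent it by $f\colon\Sigma\to\R/\Z$. A lift $\tilde f\colon\tS\to\R$ is $g$-invariant, so its restrictions to $K$ and $\tilde\beta$ descend to a lift of $f$ on $q(K)\cup\beta$. Lemma \ref{lem:level}(1) shows that $Q(K,\beta)\ne\emptyset$.

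Now let $a\in Q(K,\beta)$ and $a'\in Q(K,\beta')$. By Lemma \ref{lem:disk}, choose a free disk $D$ with $K$ in its interior such that $q(D)$ misses $a$, $a'$, and whichever of $\beta,\beta'$ are closed. Identify $q(D)$ with a round disk. If $\beta$ is closed, put $b=\beta$. Otherwise the interior of $\beta$ contains a bridge for $D$, and we close this up by a chord of $q(D)$ to obtain $b$. Then $b$ is simple and non-contractible, and it misses $a$. Define $b'$ from $\beta'$ in the same way, with $b'=b$ if $\beta'=\beta$. If $\beta'\ne\beta$, then $b$ and $b'$ share at most two points, since distinct chords meet at most once. So $d(b,b')$ is uniformly bounded, and therefore so is $d(a,a')$.
\end{proof}

For a curve $c$, let $\pi_K(c)\subset Q(K)$ be the union of the sets $Q(K,\beta)$ over the bridges $\beta\subset c$. Lemma \ref{lem:bridge} applies to any two bridges lying in equal or adjacent curves. Hence
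\begin{equation}\label{eq:lip}
\diam\bigl(\pi_K(c)\cup\pi_K(c')\bigr)\le A\bigl(d(c,c')+1\bigr).
\end{equation}
If $c\in Q(K)$, then every element of $\pi_K(c)$ is adjacent to $c$. Together with \eqref{eq:lip} this gives, for every curve $c$,
\begin{equation}\label{eq:retract}
d(c,a)\le(A+1)\bigl(d(c,Q(K))+1\bigr)\quad\text{for all }a\in\pi_K(c).
\end{equation}

\begin{prop}\label{prop:Q}
There are constants $\kappa,\kappa'$ and a function $\psi$ such that the following hold for all free continua $K,K'$ and all $r\geq 0$.
\begin{enumerate}
\item The set $Q(K)$ is $\kappa$-quasiconvex.
\item If $K'$ meets two different translates of $K$, then $N_rQ(K)\cap N_rQ(K')$ has diameter at most $\psi(r)$.
\item If $K\cup K'$ is a free continuum, then $N_rQ(K)\cap N_rQ(K')\subset N_{\psi(r)}Q(K\cup K')$.
\item If $K_n\to K$ and $c\in N_rQ(K_n)$ for infinitely many $n$, then $c\in N_{\psi(r)}Q(K)$.
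\item If $K_n\to K$, then $d(o,Q(K_n))\ge d(o,Q(K))-\kappa'$ for all large $n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $a,b\in Q(K)$. Applying $\pi_K$ to a geodesic, we join $a$ to $b$ within $Q(K)$ by at most $d(a,b)+2$ steps of size at most $2A+1$. A chain of such steps in $Q(K)$ from $a$ to $b$ with the fewest steps is therefore a uniform quasi-geodesic, and the Morse lemma gives (1). From now on $C$ denotes the constant of Section \ref{sec:hyp} for this $\kappa$.

(2) Let $b,b'\in Q(K')$. Choose a free disk $D'\supset K'$ with $b,b'\in Q(D')$. Some arc in $D'$ joins two translates of $K$. It embeds in $\Sigma$, and its image contains a bridge for $K$ which misses $b$ and $b'$. By Lemma \ref{lem:bridge}, the set $\pi_K(b)\cup\pi_K(b')$ has diameter at most $2A$. So $\pi_K(Q(K'))$ has diameter at most $2A$. If $c\in N_rQ(K)\cap N_rQ(K')$, then \eqref{eq:retract} and \eqref{eq:lip} bound the distance from $c$ to this set in terms of $r$.

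(3) Let $c\in N_rQ(K)$ and let $b\in Q(K')$ satisfy $d(b,c)\le r$. Any bridge $\beta\subset b$ for $K$ is also a bridge for $K\cup K'$. Hence $\pi_K(b)$ contains the nonempty subset $Q(K\cup K',\beta)$ of $Q(K\cup K')$. Now apply \eqref{eq:retract} and \eqref{eq:lip} again.

(4) We may assume that $c\notin Q(K)$. Choose a bridge $\beta\subset c$ and a curve $a\in Q(K,\beta)$. A lift of $\beta$ runs from $x$ to $gy$, where $x,y\in K$ and $g\ne1$. Choose $x_n,y_n\in K_n$ converging to $x$ and $y$, with $x_n=y_n$ if $x=y$. For large $n$ there are homeomorphisms $\varphi_n$ of $\Sigma$, converging uniformly to the identity, which send $q(x)$ to $q(x_n)$ and $q(y)$ to $q(y_n)$.

For large $n$ the continuum $K_n$ is free and $\varphi_n\beta$ has a lift from $x_n$ to $gy_n$. So $\varphi_n\beta$ contains a bridge for $K_n$. Also $a$ misses $q(K_n)\cup\varphi_n\beta$ for large $n$, so $a\in\pi_{K_n}(\varphi_nc)$. Finally $c$ and $\varphi_nc$ both miss a fixed parallel copy of $c$, so $d(c,\varphi_nc)\le2$. Take such an $n$ with $c\in N_rQ(K_n)$. Then \eqref{eq:retract} gives $d(c,a)\le2+(A+1)(r+3)$.

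(5) Fix a geodesic from $o$ to some $a\in Q(K)$. For large $n$ we have $a\in Q(K_n)$. By (H2) the geodesic has a vertex $v_n\in N_CQ(K_n)$ with $d(o,v_n)\le d(o,Q(K_n))+C$. The geodesic has finitely many vertices, so for large $n$ the vertex $v_n$ occurs infinitely often in the sequence. Then (4) gives $d(v_n,Q(K))\le\psi(C)$. Take $\kappa'=C+\psi(C)$.
\end{proof}

\section{Foliations from boundary points}\label{sec:fol}

For $\xi\in\partial\C$ and for a curve $c$, we define
\[
\F_\xi=\{K\in\K: K\text{ is free and }\xi\in\partial Q(K)\},\qquad \F_c=\{K\in\K:K\subset q^{-1}(c)\}.
\]
In both cases, $K\in\F_x$ implies $x\in Q(K)^+$. The assignment $x\mapsto\F_x$ is clearly equivariant. The goal of this section is to show that $\F_\xi$ is an ending foliation. The next lemma says that a plaque which almost closes up is avoided only by curves far from $o$.

\begin{lemma}\label{lem:gap}
Let $x_n\in\C\cup\partial\C$ converge to $\xi\in\partial\C$. Let $K_n\in\F_{x_n}$ be free, and suppose that $d(o,Q(K_n))$ is bounded. Then $\gap(K_n)$ is bounded away from zero and $\diam K_n$ is bounded.
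\end{lemma}

\begin{proof}
Suppose that $\gap(K_n)\to0$ along a subsequence. After translating the $K_n$ and passing to a further subsequence, there are $z\in\tS$ and $g_n\ne1$ such that the distances from $z$ to $K_n$ and to $g_nK_n$ tend to zero. Let $k_0$ be given by (H3) for the sets $Q(K_n)$. Choose $k,l\ge k_0$ with $d(\rho_k,\rho_l)>\psi(C)$. Each of $\rho_k,\rho_l$ is within distance one of a curve missing $q(z)$. So both lie in $N_1Q(B)$ for some small free closed ball $B$ centered at $z$. For large $n$ both also lie in $N_CQ(K_n)$, and $K_n$ meets $B$ and $g_n^{-1}B$. This contradicts Proposition \ref{prop:Q}(2).

So there is $\epsilon>0$ such that the $\epsilon$-neighborhood of each $K_n$ embeds in $\Sigma$. This neighborhood contains at least $\lfloor\diam K_n/2\epsilon\rfloor$ disjoint open balls of radius $\epsilon$. Comparing areas bounds $\diam K_n$.
\end{proof}

\begin{lemma}\label{lem:limits}
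Let $\xi\in\partial\C$.
\begin{enumerate}
\item If $x_n\to\xi$ in $\C\cup\partial\C$ and $K_n\in\F_{x_n}$ converge to $K$, then $K\in\F_\xi$.
\item If $K_n\in\F_\xi$ and $\diam K_n\to\infty$, then $d(o,Q(K_n))\to\infty$, and every sequence $c_n\in Q(K_n)$ converges to $\xi$.
\item For each $R$ there is $r$ with the following property. If $Z_n\to K\in\F_\xi$ and $\diam K\ge r$, then for all large $n$ we have $(x|\xi)\ge R$ for every $x\in Q(Z_n)^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The diameters of the $K_n$ are bounded. If $K_n$ is not free, then $x_n$ is a curve and $K_n$ contains a fundamental arc of it. In that case $K_n$ contains free arcs of arbitrarily small gap. By Lemmas \ref{lem:level}(2) and \ref{lem:gap}, this happens for only finitely many $n$. The same lemmas now show that $d(o,Q(K_n))$ is bounded and that $\gap(K)>0$, so $K$ is free. By (H3) and Proposition \ref{prop:Q}(4), we have $d(\rho_k,Q(K))\le\psi(C)$ for all $k\ge k_0$. Thus $\xi\in\partial Q(K)$.

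(2) The first assertion follows from Lemma \ref{lem:gap}, applied to subsequences with $x_n=\xi$. The second then follows from (H1).

(3) Pick $a\in Q(K)$. For large $n$, the continuum $Z_n$ is free and $a\in Q(Z_n)$. By (H1) and Proposition \ref{prop:Q}(5), both $(x|a)$ and $(a|\xi)$ are at least $d(o,Q(K))-C-\kappa'$. By hyperbolicity, $(x|\xi)$ is at least $d(o,Q(K))$ minus a uniform constant. By (2) this exceeds $R$ once $\diam K$ is large.
\end{proof}

\begin{prop}\label{prop:ending}
For each $\xi\in\partial\C$ the set $\F_\xi$ is an ending foliation with plaques of every diameter. The map $\xi\mapsto\F_\xi$ is injective.
\end{prop}

\begin{proof}
The set $\F_\xi$ is invariant under $\Gamma$ and under passing to subcontinua. It is closed by Lemma \ref{lem:limits}(1). It contains every point $z$, because $N_1Q(\{z\})$ contains every curve.

Suppose that $K,K'\in\F_\xi$ intersect. The set $N_CQ(K)\cap N_CQ(K')$ contains $\rho_k$ for all large $k$, so it is unbounded. By Proposition \ref{prop:Q}(2), the only translate of $K$ which meets $K'$ is $K$ itself. Hence $K\cup K'$ is free, and Proposition \ref{prop:Q}(3) shows that $K\cup K'\in\F_\xi$. So $\F_\xi$ is a generalized foliation. Its plaques are free, so (E1) holds.

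Let $z\in\tS$ and $r>0$. Choose curves through $q(z)$ converging to $\xi$, and arcs of diameter $r$ starting at $z$ in their lifts. By Lemma \ref{lem:limits}(1), a subsequential limit is a plaque of diameter $r$ containing $z$. So there are plaques $K_n\ni z$ with $\diam K_n\to\infty$. By Lemma \ref{lem:limits}(2), any such sequence determines $\xi$. This proves injectivity.

Finally, suppose that the image of the leaf through $z$ misses the image of a transversal $T$. By Lemma \ref{lem:basic}(3) we may take $T$ free. Lemma \ref{lem:level}(1) provides curves $c_n\in Q(K_n)\cap Q(T)$, and these converge to $\xi$. Then $T\in\F_\xi$, which is a contradiction. This proves (E2).
\end{proof}

\section{Long plaques cross every transversal}\label{sec:long}

This section does not use the fine curve graph. We show that in an ending foliation every sufficiently long plaque meets a given transversal, and that the intersection survives small perturbations of both. The idea is that a long plaque avoiding a transversal would have many side branches reaching the transversal, and the Euler characteristic leaves no room for these.

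\begin{lemma}\label{lem:star}
Let $D$ be a free closed disk with smooth boundary, let $U\subset\tS$ be a free open set, and let $V$ be a component of $U\setminus\Gamma D$. Then at most $4-2\chi(\Sigma)$ translates of $D$ meet $\overline V\cap U$.
\end{lemma}

\begin{proof}
Suppose that $m\ge2$ translates meet $\overline V\cap U$. Near each point of $\overline V\cap U\cap\Gamma D$, the set $V$ contains a one-sided neighborhood of the boundary of the relevant translate. So $U$ contains an embedded star with $m$ edges, whose outer endpoints lie on these $m$ translates and which otherwise lies in $V$. Since $U$ is free, the star embeds in $\Sigma$, where it meets $q(D)$ only at its outer endpoints.

Collapse $q(D)$ to a point. We obtain a graph with two vertices and $m$ edges joining them, in a surface homeomorphic to $\Sigma$. Any two edges form a non-contractible loop, because their lifts end on different translates of $D$. Hence each complementary disk has at least four sides, and there are at most $m/2$ such disks. Therefore $\chi(\Sigma)\le2-m+m/2$.
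\end{proof}

\begin{defn}
A continuum $K$ \emph{crosses} a continuum $T$ if there is $\epsilon>0$ such that $q(K')\cap q(T')\ne\emptyset$ for all continua $K'$ and $T'$ within Hausdorff distance $\epsilon$ of $K$ and $T$ respectively.
\end{defn}

\begin{prop}\label{prop:cross}
Let $\F$ be an ending foliation and $T$ a free transversal. Then every plaque of sufficiently large diameter crosses $T$.
\end{prop}

\begin{proof}
Let $\Lc$ be the set of plaques which do not cross $T$. It is closed and $\Gamma$-invariant, and it has the following property.
\begin{itemize}
\item[$(*)$] If $x\in K\in\Lc$ and $r<\diam K$, then $x$ lies in a member of $\Lc$ which has diameter $r$ and is contained in $K$.
\end{itemize}
To see this, take $K_n\to K$ and $T_n\to T$ with $q(K_n)\cap q(T_n)=\emptyset$, and take $x_n\in K_n$ converging to $x$. A subsequential limit of subcontinua of $K_n$ of diameter $r$ containing $x_n$ has the required properties.

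Suppose that $\Lc$ has members of arbitrarily large diameter. Call a closed $\Gamma$-invariant subset of $\tS$ \emph{long} if it contains members of $\Lc$ of every diameter. By $(*)$, the set $\tS$ is long. For a long set $M$ and a number $r$, the members of $\Lc$ of diameter $r$ which lie in $M$ and meet a fixed compact fundamental domain form a nonempty compact subset of $\K$. So the intersection of a chain of long sets is long. By Zorn's lemma there is a minimal long set $M$.

Let $M_j$ be the set of points of $M$ which lie in a plaque of diameter at most $j$ meeting $\Gamma T$. Each $M_j$ is closed and $\Gamma$-invariant, and $M=\bigcup_jM_j$ by (E2). By Baire's theorem, some $M_j$ has nonempty interior $O$ in $M$. By minimality $M\setminus O$ is not long. So there is $r$ such that every member of $\Lc$ of diameter $r$ contained in $M$ meets $O$.

Fix a free disk $D$ with $T$ in its interior, and let $m=5-2\chi(\Sigma)$. Take $K\in\Lc$ of very large diameter with $K\subset M$. By $(*)$, each point of $K$ is within $r$ of $K\cap O$. So $K\cap O$ contains points $x_1,\dots,x_m$ whose mutual distances exceed $2j+2+\diam D$. For each $i$, choose a plaque $P_i\ni x_i$ of diameter at most $j$ which meets $\Gamma T$. The union $K\cup P_1\cup\dots\cup P_m$ is a plaque, so it is free. Choose $\epsilon\in(0,1)$ such that its open $\epsilon$-neighborhood $U$ is free.

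Since $K\in\Lc$, there are continua $K'$ and $T'$ at Hausdorff distance less than $\epsilon$ from $K$ and $T$, with $T'\subset\operatorname{int}D$ and $T'\cap\Gamma K'=\emptyset$. By Lemma \ref{lem:disk}, there is a free smooth disk $D'\supset T'$ whose boundary lies in $\operatorname{int}D\setminus\Gamma K'$. Then $D'\subset D$. Each translate of $K'$ is connected, misses $\partial D'$, and has diameter greater than $\diam D$. So $K'$ misses $\Gamma D'$. Let $V$ be the component of $U\setminus\Gamma D'$ containing $K'$.

The open $\epsilon$-neighborhood $U_i\subset U$ of $P_i$ is path connected, and it meets both $K'$ and $\Gamma T'\subset\Gamma D'$. Follow a path in $U_i$ from $K'$ until it first reaches $\Gamma D'$. Its endpoint lies in $\overline V\cap U_i\cap g_iD'$ for some $g_i\in\Gamma$. No translate of $D$ meets two of the sets $U_i$, so $g_1,\dots,g_m$ are distinct. This contradicts Lemma \ref{lem:star}.
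\end{proof}

\section{Boundary points from foliations}\label{sec:points}

Fix an ending foliation $\F$. We say that a sequence of curves $c_n$ is \emph{tangent} to $\F$ if every subsequential limit of continua $K_n\in\F_{c_n}$ is a plaque. Similarly, a sequence of continua $Z_n$ is \emph{tangent} to $\F$ if every subsequential limit of translates of subcontinua of $Z_n$ is a plaque. Any sequence of plaques is tangent.

\begin{lemma}\label{lem:propagate}
Suppose that $Z_n$ is tangent to $\F$ and that $\diam Z_n\to\infty$. Then every sequence $c_n\in Q(Z_n)$ is tangent to $\F$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:basic}(3), after passing to a subsequence there are $T_n\in\F_{c_n}$ converging to a free transversal $T$. Given $r$, choose subcontinua of $Z_n$ of diameter $r$. Along a further subsequence, suitable translates $K_n$ of these converge to a plaque $K$ of diameter $r$. Since $q(K_n)\cap q(T_n)=\emptyset$, the plaque $K$ does not cross $T$. For large $r$ this contradicts Proposition \ref{prop:cross}.
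\end{proof}

\begin{lemma}\label{lem:diverge}
If a sequence of curves $c_n$ is tangent to $\F$, then $d(o,c_n)\to\infty$.
\end{lemma}

\begin{proof}
The diameters of any fundamental arcs of the $c_n$ tend to infinity. Otherwise translates of these arcs would subconverge to a plaque of gap zero. In particular, a constant sequence is not tangent.

Next let $c'_n$ be adjacent to $c_n$ for each $n$. The two curves share at most one point, so $c_n$ has a fundamental arc whose interior misses $q^{-1}(c_n')$. Shortening these arcs slightly gives a tangent sequence $Z_n$ with $\diam Z_n\to\infty$ and $c_n'\in Q(Z_n)$. By Lemma \ref{lem:propagate}, the sequence $c_n'$ is tangent.

Suppose that $d(o,c_n)=k$ along a subsequence. Applying the last paragraph $k$ times along geodesics from $c_n$ to $o$ shows that the constant sequence $o$ is tangent. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:onto}
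There is $\xi\in\partial\C$ with $\F=\F_\xi$.
\end{prop}

\begin{proof}
Every leaf is unbounded. Indeed, by Lemma \ref{lem:basic}(2) a bounded leaf would be a plaque $K$. A fundamental arc of a curve in $Q(K)$ would then be a transversal violating (E2).

So there are plaques $K_1\subset K_2\subset\cdots$ with $\diam K_n\to\infty$. By Lemmas \ref{lem:propagate} and \ref{lem:diverge}, we have $d(o,Q(K_n))\to\infty$. The sets $Q(K_n)$ are nested and $\kappa$-quasiconvex. By (H1) there is a point $\xi\in\partial\C$ to which every sequence $c_n\in Q(K_n)$ converges.

Let $P\in\F$. For each $n$, either $q(P)$ misses $q(K_n)$, or $gP\cup K_n$ is a plaque for some $g\in\Gamma$. In both cases Lemma \ref{lem:level} gives $Q(P)\cap Q(K_n)\ne\emptyset$. Hence $\xi\in\partial Q(P)$. This shows that $\F\subset\F_\xi$.

Suppose that $T\in\F_\xi\setminus\F$. Then $T$ is a free transversal of $\F$. By Proposition \ref{prop:cross}, there is $r$ such that every plaque of $\F$ of diameter $r$ meets $\Gamma T$. So for large $n$ every point of $K_n$ is within $r$ of $K_n\cap\Gamma T$, and $K_n$ meets two different translates $gT$ and $hT$. By Proposition \ref{prop:ending}, the union $gT\cup K_n\cup hT$ belongs to $\F_\xi$. But it is not free, which is a contradiction.
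\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:ending} and \ref{prop:onto}, the map $\xi\mapsto\F_\xi$ is an equivariant bijection onto $\EF(\Sigma)$. Both spaces are first countable. So it remains to show that a sequence $x_n$ in $\C\cup\partial\C$ converges to $\xi$ if and only if every subsequential limit of continua $K_n\in\F_{x_n}$ lies in $\F_\xi$.

The forward implication is Lemma \ref{lem:limits}(1). For the converse, fix $R$ and let $r$ be given by Lemma \ref{lem:limits}(3). Choose $Z_n\in\F_{x_n}$ of diameter $r$ meeting a fixed compact fundamental domain. Every subsequence has a further subsequence along which $Z_n$ converges, and by hypothesis the limit is in $\F_\xi$. Since $x_n\in Q(Z_n)^+$, we eventually have $(x_n|\xi)\ge R$ along this further subsequence. Thus $\liminf(x_n|\xi)\ge R$. Since $R$ was arbitrary, $x_n\to\xi$.
\end{proof}

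\section{Invariant foliations of homeomorphisms}\label{sec:lox}

Recall that an isometry of a hyperbolic graph is elliptic (it has bounded orbits), parabolic, or loxodromic, and that a parabolic isometry fixes exactly one boundary point.

\begin{proof}[Proof of Theorem \ref{thm:lox}]
For every free continuum $K$ we have
\begin{equation}\label{eq:move}
d\bigl(o,Q(\tilde f^{\,n}K)\bigr)=d\bigl(f^{-n}o,Q(K)\bigr).
\end{equation}
Suppose that $f$ is loxodromic, with repelling point $\xi$. Then $(f^{-n}o)_{n\ge0}$ is a quasi-geodesic ray converging to $\xi$. If $K\in\F_\xi$, this ray stays a bounded distance from the quasiconvex set $Q(K)$. Since $\tilde f^{\,n}K\in\F_\xi$, equation \eqref{eq:move} and Lemma \ref{lem:gap} show that $K\in\F^s(f)$.

If $K\notin\F_\xi$, then $K$ contains a free transversal $T$. Since $\xi\notin\partial Q(T)$, the products $(f^{-n}o|c)$ are bounded uniformly over $n\geq0$ and $c\in Q(T)$. So $d(f^{-n}o,Q(T))$ grows linearly. By \eqref{eq:move} and Lemma \ref{lem:level}(2), the diameter of $\tilde f^{\,n}K\supset\tilde f^{\,n}T$ grows at least linearly. Thus $\F^s(f)=\F_\xi$. The same argument for $f^{-1}$ shows that $\F^u(f)$ is the foliation of the attracting point.

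Conversely, suppose that $\F^s(f)$ and $\F^u(f)$ are distinct ending foliations. They are $f$-invariant, so $f$ fixes two boundary points and is not parabolic. Suppose that $f$ is elliptic and let $K\in\F^u(f)$. Then \eqref{eq:move} is bounded and each $\tilde f^{\,n}K$ lies in $\F^u(f)$. By Lemma \ref{lem:gap}, we have $K\in\F^s(f)$. By symmetry $\F^s(f)=\F^u(f)$, which is a contradiction.
\end{proof}

The next corollary is a version for arbitrary subgroups of the alternative that \cite{BHW2} proves for groups containing a pseudo-Anosov map.

\begin{cor}
Let $G<\Homeo(\Sigma)$ have unbounded orbits in $\C$. Then either $G$ contains a nonabelian free group, or a subgroup of index at most two preserves an ending foliation. A homeomorphism acting parabolically preserves exactly one ending foliation.
\end{cor}

\begin{proof}
By Gromov's classification of actions on hyperbolic spaces \cite{Gro}, either $G$ contains two independent loxodromic elements, and hence a nonabelian free group, or it has an orbit of at most two points in $\partial\C$. Now apply Theorem \ref{thm:main}.
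\end{proof}

\section{Surfaces of finite positive genus}\label{sec:genus}

In this section we prove Theorem \ref{thm:nonsep}. Let $S=\Sigma\setminus E$ carry a complete hyperbolic metric of the first kind. Let $\G\subset\C$ be the subgraph spanned by the simple closed geodesics of $S$ which are non-contractible in $\Sigma$. Geodesics are in minimal position, so $\NC(S)$ is the subgraph of $\G$ spanned by the nonseparating geodesics. As usual, in genus one we allow adjacent curves of $\NC(S)$ to meet once. Each curve $c$ contained in $S$ is isotopic in $S$ to a unique $c^*\in\G$.

The inclusion $S\to\Sigma$ lifts to a map $\iota\colon\Hbb^2\to\tS$ with image $q^{-1}(S)$. The set $E$ can be covered by the interiors of finitely many disjoint closed disks of arbitrarily small diameter. This has two consequences. First, $\iota$ is uniformly continuous, because a hyperbolic segment of length at most one lies either in one of the disks or in a fixed compact subset of $S$. Second, any finite union of curves, being closed and nowhere dense, can be moved off $E$ by a homeomorphism supported in the disks.

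The following lemma is a variant of the comparison with surviving curve graphs in \cite{BHW1}.

\begin{lemma}\label{lem:embed}
The inclusion $\G\to\C$ is an isometric embedding, and the inclusion $\NC(S)\to\G$ is a quasi-isometry.
\end{lemma}

\begin{proof}
Consider a path in $\C$ with endpoints in $\G$. Move it into $S$ by a homeomorphism supported in disks which miss its two endpoints, and replace each curve $c$ by $c^*$. This gives a path in $\G$ which is no longer.

In genus one $\NC(S)=\G$. In higher genus, assign to $c\in\G$ the set of nonseparating geodesics which are equal to $c$ or disjoint from it. This set is nonempty and has diameter at most two in $\NC(S)$, since both sides of a separating $c$ have positive genus. The sets assigned to adjacent vertices intersect. So this assignment is a coarsely Lipschitz coarse inverse to the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonsep}]
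By Lemma \ref{lem:embed}, the space $\partial\NC(S)$ is homeomorphic to $\partial\G\subset\partial\C$. By Theorem \ref{thm:main}, it suffices to show that $\xi\in\partial\G$ if and only if $\F_\xi$ is geodesic on $S$.

Suppose that $c_n\in\G$ converge to $\xi$. Pass to a subsequence so that their preimages in $\Hbb^2$ converge, as closed sets of geodesics, to the preimage $\tL$ of a geodesic lamination $\Lambda$. If a segment $\sigma$ lies in a leaf of $\tL$, then $\iota(\sigma)$ is a limit of elements of $\F_{c_n}$, so it is a plaque. If $\sigma$ misses $\tL$, then $c_n\in Q(\iota(\sigma))$ for large $n$. So $\iota(\sigma)$ contains no free transversal, and it is a plaque by Lemma \ref{lem:basic}(3). Segments whose interiors miss $\tL$ are limits of these. Hence $\F_\xi$ is geodesic on $S$.

Conversely, suppose that $\F_\xi$ is geodesic on $S$, with lamination $\Lambda$. By (E1), the lamination $\Lambda$ is nonempty and no element of $\G$ is a leaf of it. There are two cases.

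\smallskip
\emph{Case 1: $\iota(\ell)$ is bounded for each leaf $\ell$ of $\tL$.} By a \emph{frame} we mean either a leaf of $\tL$, or the union of two leaves with a segment which joins them and whose interior misses $\tL$. Every $x\in\Hbb^2$ lies in a frame. Indeed, since the metric is of the first kind, each open arc of $\partial\Hbb^2$ contains both endpoints of some leaf. So for $x\notin\tL$, the geodesic through $x$ in a generic direction meets $\tL$ on both sides of $x$. By Lemma \ref{lem:basic}(2), the set $\overline{\iota(H)}$ is a plaque for each frame $H$.

If a curve $c\subset S$ misses the image of a frame $H$, then so does $c^*$. To see this, let $\tilde c$ be a lift of $c$ to $\Hbb^2$. The connected set $H$ lies on one side of $\tilde c$. So the leaves in $H$ lie in one closed half-plane bounded by the geodesic with the same endpoints as $\tilde c$. This geodesic is not a leaf. So the leaves in $H$, and by convexity all of $H$, lie in the open half-plane.

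Suppose first that there are frames $H_n$ with $\diam\iota(H_n)\to\infty$. Choose plaques $K_n\subset\iota(H_n)$ with $\diam K_n\to\infty$, and curves $c_n\in Q(\overline{\iota(H_n)})$ contained in $S$. Then $c_n^*\in Q(K_n)$. Suppose instead that $\diam\iota(H)\le R$ for all frames. Take any plaques $K_n$ with $\diam K_n\to\infty$. Let $K_n'$ be the closure of the union of the plaques of diameter at most $R$ which meet $K_n$. This is a plaque, so there is a curve $c_n\in Q(K_n')$ contained in $S$. Each point of $K_n\cap q^{-1}(S)$ lies in $\iota(H)$ for a frame $H$, and then $\iota(H)\subset K_n'$. So again $c_n^*\in Q(K_n)$. In both situations $c_n^*\to\xi$, by Lemma \ref{lem:limits}(2).

\smallskip
\emph{Case 2: some half leaf of $\tL$ has unbounded image under $\iota$.} Let $\ell$ be its projection to $S$. It is not periodic, since no leaf lies in $\G$. Fix $a\in\G$. Proposition \ref{prop:cross}, applied to a free transversal in $q^{-1}(a)$, shows that every tail of $\ell$ crosses $a$. Let $z\in a$ be an accumulation point of the crossings, and let $I_n\subset a$ be closed arcs around $z$ shrinking to $z$.

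The arc $I_n$ cuts a tail of $\ell$ into infinitely many \emph{return arcs}. Call a return arc \emph{one-sided} if both of its ends are on the same side of $I_n$. Successive one-sided arcs use opposite sides. So, after shortening the tail, either there are no one-sided arcs or they occur on both sides.

We can choose return arcs $\alpha_n$ in these tails whose lifts to $\tS$ have diameters tending to infinity. Indeed, a return arc whose lift joins two different lifts of $I_n$ gives a plaque of small gap, and this plaque has large diameter by Lemma \ref{lem:basic}(1). If there is no such arc, then the lifted tail keeps returning to a single lift of $I_n$. As the tail is unbounded, it then contains return arcs of arbitrarily large diameter.

We close up $\alpha_n$ in the usual way. If it is not one-sided, join its ends along $I_n$. Otherwise take a one-sided arc on the other side, and join the two pairs of ends along $I_n$ in the order-preserving way. After a small perturbation this gives a simple closed curve. It consists of one or two geodesic arcs, whose lengths are bounded below by the width of a collar of $a$. The jumps at the junctions tend to zero in the unit tangent bundle, because the tangent lines of $\Lambda$ vary continuously and are transverse to $a$ at $z$. So for large $n$ this curve is homotopic to a simple closed geodesic $e_n$ of $S$ which fellow travels it with error tending to zero (see \cite[Section 4.2]{CEG}).

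Fix $R$ and let $r$ be given by Lemma \ref{lem:limits}(3). Choose subarcs of the $\alpha_n$ whose lifts to $\tS$ have diameter $r$. Along a subsequence, suitable lifts converge to a plaque $K$. Since $\iota$ is uniformly continuous, there are continua $Z_n\subset q^{-1}(e_n)$ which also converge to $K$. The set $Q(Z_n)^+$ meets $\G$. Indeed, either $e_n\in\G$, or $e_n$ bounds a disk in $\Sigma$ and is then disjoint from some element of $\G$. So some $c\in\G$ has $(c|\xi)\ge R$. Since $R$ was arbitrary, $\xi\in\partial\G$.
\end{proof}

\section{Laminations and the loop graph}\label{sec:loop}

Let $S$ be an infinite type surface with an isolated puncture $p$ and a complete hyperbolic metric of the first kind. A \emph{ray} is a simple complete geodesic coming out of the cusp $p$, and a \emph{loop} is a ray which returns to $p$. We use the upper half-plane model, with $p$ lifting to $\infty$ and with the stabilizer of $\infty$ generated by $t(z)=z+1$. A ray lifts to a vertical line, and we topologize the set of rays by the feet of these lines in $\R/\Z$.

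Let $\Ray$ be the graph whose vertices are the rays and whose edges join disjoint rays. The loops span $L(S;p)$. A ray is \emph{high-filling} if its component in $\Ray$ contains no loop.

\begin{thm}[Bavard--Walker \cite{BW2}]\label{thm:BW}
Each component of $\Ray$ consisting of high-filling rays is a clique. The set of these cliques, with the quotient topology from the space of high-filling rays, is equivariantly homeomorphic to $\partial L(S;p)$.
\end{thm}

For a ray $\gamma$ which is not a loop, the \emph{limit set} $\omega(\gamma)$ is the set of accumulation points of $\gamma(s)$ as $s\to+\infty$. A simple geodesic entering a small enough horocyclic neighborhood of $p$ runs straight into the cusp, so $\omega(\gamma)$ misses a neighborhood of $p$. It is a possibly empty geodesic lamination, and its lifted leaves are the accumulation points of the lifts of $\gamma$ in the space of geodesics. It misses $\gamma$ and every ray disjoint from $\gamma$.

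The coarse Hausdorff topology on laminations is generated by the conditions that some lifted leaf lies in a given open set of geodesics. It is second countable, and $\Lambda_n\to\Lambda$ if and only if each leaf of $\tL$ is a limit of leaves $\ell_n$ of $\tL_n$.

If $\Lambda$ satisfies (L1), we call a complete geodesic from $p$ which stays in $P$ a \emph{spike} of $\Lambda$.

\begin{lemma}\label{lem:spikes}
Let $\Lambda$ satisfy \textup{(L1)}. Then $\Lambda$ has at least one spike. The spikes are pairwise disjoint rays, none of them is a loop, and together they determine $P$.
\end{lemma}

\begin{proof}
The leaves of $\tL$ are semicircles of bounded height. The open intervals of $\R$ which they span are nested or disjoint, and each lies in a maximal one because $\tL$ is closed. The feet of the lifted spikes form the complement of the union of these intervals. So this set of feet is nonempty, and its complementary components are the maximal intervals. The lift $\widetilde P$ of $P$ at $\infty$ is the region above the corresponding semicircles, so it is determined by the spikes. By (L1) we have $P=\widetilde P/\langle t\rangle$, so the spikes are simple and pairwise disjoint. If a spike were a loop, then $\widetilde P$ would be invariant under a parabolic element not fixing $\infty$.
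\end{proof}

\begin{lemma}\label{lem:limitset}
If $\gamma$ is high-filling, then $\omega(\gamma)$ is an ending lamination of $(S,p)$, and its spikes are the members of the clique of $\gamma$.
\end{lemma}

\begin{proof}
Let $\Lambda=\omega(\gamma)$, and let $P\supset\gamma$ be the component of $S\setminus\Lambda$ containing the cusp. Suppose that $P$ is not a once-punctured disk. Then it contains an essential simple arc from $p$ to $p$. The lifts of $P$ are convex, so $P$ contains a loop $\alpha$. Since $\alpha$ misses $\omega(\gamma)$, the set $\alpha\cap\gamma$ is finite. It is nonempty because $\gamma$ is high-filling.

We use the surgery from the proof of \cite[Corollary 8.2]{CR}. Let $x$ be the first point of $\alpha$ lying on $\gamma$. The initial segments of $\alpha$ and $\gamma$ up to $x$ form a simple arc from $p$ to $p$. It is essential, since distinct asymptotic geodesics of $\Hbb^2$ do not meet. It can be pushed off $\gamma$, since $\gamma$ does not accumulate on itself. Straightening gives a loop disjoint from $\gamma$, which is a contradiction. So (L1) holds.

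Each spike is equal to $\gamma$ or disjoint from it, by Lemma \ref{lem:spikes}. Conversely, a ray disjoint from $\gamma$ misses $\Lambda$, so it is a spike. Thus the spikes form the clique of $\gamma$. Moreover $\Lambda$ is the frontier of $P$, because $\Lambda=\omega(\gamma)\subset\overline P\setminus P\subset\Lambda$.

All of this applies to any other member $\gamma'$ of the clique. So $\omega(\gamma')$ has the same spikes as $\Lambda$. By Lemma \ref{lem:spikes} it has the same region $P$, and hence $\omega(\gamma')=\Lambda$ (compare \cite[Lemma 6.3]{CR}). This proves (L2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
By Lemma \ref{lem:limitset}, the map $\omega$ induces an injection from cliques of high-filling rays to ending laminations. It is equivariant, since mapping classes lift to homeomorphisms of the space of geodesics. To see that it is surjective, let $\Lambda$ be an ending lamination. A ray disjoint from a spike $\gamma$ misses $\omega(\gamma)=\Lambda$, so it is again a spike. Thus the spikes form a component of $\Ray$ without loops, and this clique is sent to $\Lambda$. By Theorem \ref{thm:BW}, it remains to compare the topologies.

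Let $\gamma_n\to\gamma$ be high-filling rays, with limit sets $\Lambda_n$ and $\Lambda$. Choose lifts $\tilde\gamma_n(s)=u_n+ie^{-s}$ and $\tilde\gamma(s)=u+ie^{-s}$ with $u_n\to u$. Let $x$ be a point on a leaf $\ell$ of $\tL$, and let $B$ be an open ball around $x$ of diameter less than one. There are $g,g'\in\pi_1(S)$ and $s'>s+1$ such that $g\tilde\gamma(s)$ and $g'\tilde\gamma(s')$ lie in $B$. For large $n$, so do $g\tilde\gamma_n(s)$ and $g'\tilde\gamma_n(s')$.

If $B$ missed $\tL_n$, these last two points would lie in the same lift of the punctured disk of $\Lambda_n$. Then $g^{-1}g'$ would be a power of $t$. Since $t$ preserves heights, the two points would be at distance at least $s'-s>1$, which is impossible. As $B$ can be arbitrarily small, there are leaves $\ell_n$ of $\tL_n$ whose distance to $x$ tends to zero. A subsequential limit of the $\ell_n$ other than $\ell$ would cross $\ell$, and hence would cross a lift of $\gamma$. Then $\ell_n$ would cross a lift of $\gamma_n$ for some $n$, which is impossible. So $\ell_n\to\ell$, and $\Lambda_n\to\Lambda$. Thus $\omega$ is continuous on high-filling rays, and hence on the space of cliques.

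Conversely, let $\Lambda_n\to\Lambda$ be ending laminations, and choose a spike $\gamma_n$ of each $\Lambda_n$. Every subsequence has a further subsequence along which vertical lifts of the $\gamma_n$ converge to a vertical line. This line crosses no leaf of $\tL$, because each such leaf is a limit of leaves of $\tL_n$. So it is the lift of a spike of $\Lambda$. Hence the cliques of the $\Lambda_n$ converge to the clique of $\Lambda$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{enumerate}
\item Can the whole boundary of the grand arc graph be described by generalized foliations of the end compactification? Our proof of Proposition \ref{prop:cross} uses finite genus, through Lemma \ref{lem:star}.
\item Which ending foliations are given by the fibers of an equivariant map from $\tS$ to an $\R$-tree with an isometric action of $\Gamma$?
\item Which ending foliations are preserved by a homeomorphism acting parabolically?
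\item Are the plaques of a generic ending foliation hereditarily indecomposable?
\end{enumerate}

\end{document}
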